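# Real-space renormalization and the critical disorder of the random-field Ising model to all orders in 1/d

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present a real-space renormalization group (RG) argument, with no truncation and with controlled errors, for the random-field Ising model on the $d$-dimensional cubic lattice. For fields uniform on $[-W,W]$ it locates the phase boundary to all orders in $1/d$. The critical disorder is $W_c=\mu J$, where $\mu$ is the connective constant of the self-avoiding walk. To the same accuracy $W_c$ is independent of temperature for $0\le T\le Jd^{1-a}$, for any $a>0$. The magnetization rises from zero almost to saturation within a window narrower than any power of $1/d$, and the susceptibility grows like $(W-\mu J)^{-1}$ as that window is approached.

---

The random-field Ising model [1] has the Hamiltonian

$$\mathcal H=-J\sum_{\langle xy\rangle}s_xs_y-\sum_x(H+h_x)s_x,\tag{1}$$

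where $s_x=\pm1$, $x\in\mathbb Z^d$, and the $h_x$ are independent symmetric random fields. It orders at weak disorder when $d\ge3$ [2]. Bray and Moore, and Fisher, argued that a zero-temperature fixed point governs the transition [3]. Newman, Roberts, Barkema and Sethna [4] tested this picture by summing Boltzmann factors over the configurations compatible with given block spins. They found the expected flows and estimated the critical disorder. Their calculation used sixteen spins and a truncated Hamiltonian, so its systematic error was uncontrolled.

Published rigorous work describes the two phases but leaves a wide gap between them. Order holds at every temperature below the pure critical point if the disorder is sufficiently weak [5]. Correlations decay exponentially above that temperature [6], and at low temperature when the disorder is at least of order $d^2J$ [7,8]. Mean-field theory puts the transition at disorder of order $dJ$. Corrections in $1/d$ have been computed nonrigorously for other field distributions [9].

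We show here that the block-spin construction can be iterated rigorously, and we use it to close this gap in high dimensions for fields uniform on $[-W,W]$. Let $c_n$ count the $n$-step self-avoiding walks from the origin, and let $\mu=\lim c_n^{1/n}$. The *boundary influence* is the disorder-averaged difference in $\langle s_0\rangle$ between plus and minus boundary conditions on $[-L,L]^d$. Let $M(H)$ be the averaged magnetization in the plus state, and $M_*=M(0)$.

**Theorem.** *Fix an integer $k\ge1$ and $0<a<1$. There is a $d_0(k,a)$ such that the following hold for $d\ge d_0$ and $0\le T\le Jd^{1-a}$.*

*(i) If $W>\mu J$, the boundary influence decays exponentially in $L$, and $M_*=0$.*

*(ii) If $0<W\le(\mu-d^{-k})J$, then $M_*\ge1-d^{-a/10}$.*

*(iii) If $(\mu+d^{-k})J\le W\le2dJ$, then for all small $H>0$*

$$\frac1{16(W-\mu J)}\le\frac{M(H)}H\le\frac C{W-\mu J},$$

*where $C$ is an absolute constant.*

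The expansion of $\mu$ is known to exist to all orders [10]. Throughout this temperature range, the supremum of the ordered values of $W$ therefore satisfies

$$\frac{W_c}J=2d-1-\frac1{2d}-\frac3{(2d)^2}-\frac{16}{(2d)^3}-\frac{102}{(2d)^4}-\cdots.\tag{2}$$

Part (i) is the easy half, and the main result is (ii). We first show that at $W=\mu J$ a very small uniform field nearly saturates the magnetization. For slightly smaller $W$ this gives the starting point of the RG, which then carries the order to all length scales.

We set $J=1$ and take $T>0$. Our bounds are uniform in $T$, so the case $T=0$ follows by taking limits in a finite box. Unless a box is specified, we work on a large torus of $N$ sites. We describe a configuration by its set $A$ of down spins, with edge boundary $\partial A$. Its weight is $e^{-2E(A)/T}$, where

$$E(A)=|\partial A|+\sum_{x\in A}(h_x+H).$$

Write $f(H)$ for the averaged density of $A$, and $\chi=-2f'$ for the susceptibility. We take $d$ large and fix

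$$\delta=d^{-a/4},\qquad\varepsilon=d^{-k-2},\qquad\eta=d^{-k-3},\qquad\ell=d^{k+5}.$$

We use the FKG inequality freely. A uniform variable is a $W$-Lipschitz function of a standard Gaussian. So if $W\le2d$ and $F$ is a $K$-Lipschitz function of the fields,

$$\mathbb P(F-\mathbb EF>s)\le e^{-s^2/(8d^2K^2)},\qquad\operatorname{Var}F\le4d^2K^2.\tag{3}$$

We begin with an exact decimation, which is Weitz's self-avoiding-walk recursion [11]. It was applied to random fields in Ref. [8]. On any finite graph, define the effective field $\xi$ at $x$ by $\langle s_x\rangle=\tanh(\xi/T)$. Delete $x$, and switch the fields it exerts on its neighbors from $-1$ to $+1$ one at a time. The ratio of partition functions telescopes, giving

$$\xi=(\text{field at }x)+\sum_{y\sim x}u(\xi_y),\qquad u(\xi)=\frac12\int_{\xi-1}^{\xi+1}\tanh\frac vT\,dv.$$

Here $\xi_y$ is the effective field at $y$ in the graph without $x$. In that graph, the neighbors of $x$ preceding $y$ have an added field $+1$, and those following $y$ have an added field $-1$. Differentiating and iterating gives

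$$\frac{\partial\langle s_x\rangle}{\partial h_y}=\sum_{\gamma:x\to y}\frac{\operatorname{sech}^2(\xi_0/T)}T\prod_{i=1}^{|\gamma|}u'(\xi_i),\tag{4}$$

where the sum is over self-avoiding walks. The effective field at $\gamma_i$ has the form $\xi_i=h_{\gamma_i}+g_i$, and $g_i$ does not depend on $h_{\gamma_0},\dots,h_{\gamma_i}$.

We can therefore average over $h_{\gamma_0},h_{\gamma_1},\dots$ in that order, bounding one factor at a time. For $i\geq1$, the average of the $i$th factor is $[u(W+g_i)+u(W-g_i)]/2W$. For $i=0$ the same formula holds with $\tanh(\cdot/T)$ in place of $u$. In both cases

$$\frac1W\tanh\frac{W-|g_i|-1}T\le(\text{average of factor }i)\le\frac1W.\tag{5}$$

Thus an $n$-step walk contributes at most $W^{-n-1}$, whatever deterministic fields are present. Reversing the boundary condition changes the field at each boundary site by at most $2d$. The boundary influence is then at most $2d\sum_{n\ge L}c_nW^{-n-1}$, which proves (i) for every $H$.

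If $W>2d+|H|$, each average tends to $1/W$ as $T\to0$. In every dimension, including three, the ground-state magnetization is then exactly

$$M(H)=H\sum_{n\ge0}c_nW^{-n-1}\qquad(|H|<W-2d).\tag{6}$$

A linear magnetization for uniform fields was found earlier for hysteresis on Bethe lattices [12].

Near $W=\mu$, the lower bound in (5) is useful only where the neighbors of the walk include enough spins of each sign. To control this we need a self-averaging estimate, in the spirit of Chatterjee's use of FKG [13].

**Lemma 1.** *Suppose the couplings are translation invariant and lie in $[0,1]$, and that $W\le2d$ and $T\le d$. Let $0<H_0\le1$ and $H\le H_0/2$, and pin the spins of a set $\Gamma$ up. Let $p$ be the fraction of down spins in a set $Y$. For $0<v\le1$, the joint thermal and disorder probability that*

$$p\le f(H_0)-\frac{12d|\Gamma|}{H_0|Y|}-2v$$

*is at most $2\exp(-v^2H_0^2|Y|/32d^2)$. Here $f$ refers to the unpinned system.*

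*Proof.* By FKG we may take $H=H_0/2$. Let $\bar p$ be the average of $\langle p\rangle$ over uniform fields in $[H_0/2,H_0]$.

Switch on an extra field $H_0/2$ in $Y$ alone. This lowers $\langle p\rangle$ less than the same field applied everywhere, so $\langle e^{-H_0|Y|p/T}\rangle\le e^{-H_0|Y|\bar p/T}$. The thermal probability that $p\le\bar p-v$ is therefore at most $e^{-vH_0|Y|/T}$.

The matrix $-\int_{H_0/2}^{H_0}\partial_{h_y}\langle1_A(x)\rangle\,dH$ is symmetric and nonnegative, with row sums at most one. Hence $\bar p$ is $2/(H_0\sqrt{|Y|})$-Lipschitz, and (3) applies.

Finally, the pinning cost $-\frac T2\log\langle1_{A\cap\Gamma=\emptyset}\rangle$ lies between $0$ and $6d|\Gamma|$. Its $H$-derivative is the change in $\langle|A|\rangle$ caused by pinning, and this change is nonpositive at every site. So $\mathbb E\bar p\ge f(H_0)-12d|\Gamma|/(H_0|Y|)$. ∎

At $H=0$ with no pinning, the lemma applies to both signs and gives

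$$f(H_0)\le\mathbb E\langle\min(p,1-p)\rangle+2v+4e^{-v^2H_0^2|Y|/32d^2}.\tag{7}$$

We also need a large supply of walks that do not crowd themselves. Put $r=2k+12$ and $D=4r+4k+22$. Call a self-avoiding walk *sparse* if any two of its sites more than $D$ steps apart are at graph distance greater than $2r$. Let $\tilde c_n$ count sparse walks. The next estimate is akin to Kesten's finite-memory comparison [14].

**Lemma 2.** *For $0<z\le1/\mu$,*

$$\sum_{n<\ell}\tilde c_nz^n\ge\tfrac14\min\{\ell,(1-\mu z)^{-1}\}.$$

*Proof.* Call the sum $\Sigma$, and suppose $\Sigma<\ell/4$. Then one of its terms is below $1/2$. Since $\tilde c_n$ is submultiplicative, $G=\sum_{n\ge0}\tilde c_nz^n\le2\Sigma\le\ell$.

A minimal nonsparse walk consists of a sparse walk followed by $D$ steps, and it ends within distance $2r$ of its start. At most $(3D)^Dd^{D/2}$ walks of $D$ steps join two given points. Indeed, such a walk uses at most $D$ axes on which the points differ and at most $D/2$ others. Since $z\le1/d$, the total weight $\Pi$ of minimal nonsparse walks is $O(Gd^{2r-D/2})$. Hence $\Pi G=O(1/d)\le1/2$.

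Every self-avoiding walk can be cut into alternating sparse and minimal nonsparse pieces: cut out the first minimal piece to be completed, and repeat. Using $c_n\ge\mu^n$, we obtain

$$(1-\mu z)^{-1}\le\sum_nc_nz^n\le\frac G{1-\Pi G}\le4\Sigma.\qquad∎$$

**Lemma 3.** *Let $\mu\le W\le2d$ and $T\le d^{1-a}$, and let the torus be sufficiently large. If $f(\eta)\ge\delta$, then for $|H|\le\eta/2$*

$$\chi(H)\ge\tfrac1{16}\min\{\ell/W,(W-\mu)^{-1}\}.$$

*Proof.* Let $\Gamma$ be the set of sites of a sparse walk with fewer than $\ell$ steps. Pin these spins up, and fix $x\in\Gamma$. We first show that $x$ has many down neighbors.

Let $Y_j$ be the set of sites obtained by adding $j$ distinct positive unit vectors to $x$, and let $\alpha_j$ be the fraction of down spins in $Y_j$. For $j\le r$, the set $Y_j$ contains at most $D+1$ sites of $\Gamma$. Put $\beta_r=\delta/2$ and $\beta_j=\beta_{j+1}/\log^2d$, so that $\beta_1\ge d^{-a/3}$.

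We have $|Y_r|\ge d^{2k+11}$. Lemma 1 with $H_0=\eta$ and $v=\delta/8$ then gives $\alpha_r\ge\beta_r$, except with probability $2e^{-d}$. We now pass from $Y_{j+1}$ to $Y_j$.

No two sites of $Y_j$ are adjacent. Fix the spins outside $Y_j$, with $\alpha_{j+1}\ge\beta_{j+1}$, and let $n_y$ count the down neighbors in $Y_{j+1}$ of a site $y\in Y_j\setminus\Gamma$. The field at $y$ is at most $h_y+c$, where $c=2d+1-2n_y>0$. We have $\mathbb E\tanh((h_y+c)/T)\le c/W$, and $W\ge\mu\ge2d-2$ by [10]. The probability that $y$ is up, averaged over $h_y$, is thus at most $e^{-(2n_y-3)/4d}$.

Fix $B\subset Y_j\setminus\Gamma$ with $|B|<\beta_j|Y_j|$. Let $w$ be the conditional probability that all of $Y_j\setminus(B\cup\Gamma)$ is up. Counting bonds between the two layers gives

$$\sum_{y\in Y_j\setminus(B\cup\Gamma)}n_y\ge(d-j)\big[(\beta_{j+1}-\beta_j)|Y_j|-D-1\big].$$

The average of $w$ over the fields in $Y_j$ is therefore at most $e^{-2b}$, where $b=\beta_{j+1}|Y_j|/8$.

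Consider the event that $A\cap Y_j=B$ and $\alpha_{j+1}\ge\beta_{j+1}$. The part with $w\le e^{-b}$ has probability at most $e^{-b}$. For the other part, condition on $A\cap Y_j=B$. The Gibbs law of the outside spins then does not involve the fields in $Y_j$, so Markov's inequality again gives $e^{-b}$.

There are at most $\exp(\beta_{j+1}|Y_j|/\log d)$ choices of $B$, and $\beta_{j+1}|Y_j|\ge d^{2/3}$. Each step thus fails with probability at most $e^{-\sqrt d}$. We conclude that $\alpha_1\ge\beta_1$, except with probability $re^{-\sqrt d}$.

The same argument applies with signs reversed. Write $\langle\cdot\rangle^\pm$ for the states with $\Gamma$ pinned up or down. By Markov's inequality and a union bound, with disorder probability at least $1/2$,

$$\pm\sum_{y\sim x}\langle s_y\rangle^\pm\le2d-\beta_1d\qquad\text{for all }x\in\Gamma\text{ and both signs.}\tag{8}$$

This event depends only on the fields off $\Gamma$.

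Now $g_i-H$ is a sum of terms in $[-1,1]$, one for each neighbor $y$ of $\gamma_i$. For $y\notin\Gamma$ the term is $u(\xi_y)$. Raise all the added fields to $+1$ and pin the rest of $\Gamma$ up. By FKG this gives $\xi_y\le\xi_y^+-1$, where $\langle s_y\rangle^+=\tanh(\xi_y^+/T)$. The $-1$ appears because the bond to $\gamma_i$ is absent. Hence $u(\xi_y)\le\langle s_y\rangle^+$, and likewise $u(\xi_y)\ge\langle s_y\rangle^-$.

On the event (8), therefore, $|g_i|\le2d+1-\beta_1d$ for all values of the fields on $\Gamma$. The left side of (5) is then at least $W^{-1}\tanh d^{a/2}$. So a sparse walk of $n<\ell$ steps contributes at least $W^{-n-1}/4$ to the average of (4). All other terms are nonnegative, and Lemma 2 with $z=1/W$ completes the proof. ∎

Part (iii) follows. For large $d$ the lace expansion gives $\sum_nc_nz^n\le C/(1-\mu z)$ for $z<1/\mu$, with $C$ independent of $d$ [15]. By (5), $\chi\le C/(W-\mu)$. Hence $f(\eta)\ge1/4$, and Lemma 3 gives the lower bound. Part (i) lets us pass to infinite volume.

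At $W=\mu$, the conclusion of Lemma 3 would make the magnetization at field $\eta/2$ at least $d/64$, which is impossible. Therefore

$$f(\eta)<\delta\qquad\text{at }W=\mu.\tag{9}$$

This does not yet prove order, because a state made of very large domains would also respond strongly to a tiny field. We exclude such domains by renormalization.

From now on $H=0$ and $W=\lambda\mu$ with $\lambda\le1-2\varepsilon$, which covers (ii). The procedure is as follows.

1. Divide the torus into congruent cells of $V$ sites. At level 1 these are translates of $\{0,1\}^m\times\{0\}^{d-m}$, with $m=\lfloor d^{a/20}\rfloor$. At level $j\ge2$ they are cubes of side $R_j$, with $R_2=2d^{2k+6}$ and $R_{j+1}=R_j^{20}$.

2. Record the fraction $p(Q)$ of down spins in each cell $Q$. We call $p$ a *profile*. It replaces the majority spin of Ref. [4].

3. Sum the Boltzmann factors compatible with $p$. This defines the renormalized Hamiltonian per site,
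$$X(p)=-\frac T{2N}\log(\text{Gibbs probability of }p)\ge0.$$
No interaction is discarded.

4. Measure the disorder of $p$ in two ways. The minority density $q(p)$ is the mean of $\min(p(Q),1-p(Q))$ over cells. A *domino*, meaning a pair of adjacent cells, is *defective* if its down-spin fraction lies in $[1/32,31/32]$. Let $\zeta(p)$ be the fraction of dominoes parallel to a given axis that are defective, maximized over axes.

Below, "with high probability" means with probability tending to one as $N\to\infty$, along tori divisible into the cells concerned. We prove by induction the statement

> $(S_j)$ With high probability, every level-$j$ profile with $X(p)\le\kappa_j$ satisfies $q(p)\le\theta_j$ and $\zeta(p)\le\zeta_j$.

The parameters start at

$$\kappa_1=\eta,\qquad\theta_1=17m^2\delta,\qquad\zeta_1=1088m^2\delta,$$

and for $j\ge2$ they are

$$\kappa_j=R_j^{-10},\qquad\theta_j=\theta_{j-1}+2R_j^{-1/4},\qquad\zeta_j=3R_j^{-1/4}.$$

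In particular $\theta_j\le18d^{-3a/20}$ for all $j$.

We use three general properties of $X$. For a probability law $\nu$ on configurations, with entropy $S(\nu)$, put

$$\mathcal F(\nu)=\nu(E)-\tfrac T2S(\nu),\qquad X(\nu)=\frac{\mathcal F(\nu)-\min\mathcal F}N.$$

Then $X(\nu)$ is $T/2N$ times the entropy of $\nu$ relative to the Gibbs law. Also $X(p)=X(\nu_p)$, where $\nu_p$ is the Gibbs law conditioned on $p$. Set

$$\omega=8d\sqrt{\log(V+1)/V}.$$

At level $j$ we have $\omega\le\kappa_{j+1}$. This holds at level 1 because $2^m$ exceeds every power of $d$, and at later levels because $V=R_j^d$.

First, there are at most $(V+1)^{N/V}$ profiles, and relative entropy decreases under coarse graining. Therefore

$$\nu\big(X(p)\big)\le X(\nu)+\omega.\tag{10}$$

Second, $X$ is nearly symmetric. With high probability,

$$|X(p')-X(p)|\le\omega\quad\text{whenever }p'\text{ is a translate of }p\text{ or of }1-p.\tag{11}$$

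Indeed, the free energy restricted to a profile is $\sqrt N$-Lipschitz in the fields, and its mean has these symmetries. By (3), all the restricted free energies lie within $N\omega/2$ of their means, except with probability $2(V+1)^{-N/V}$. This balance between coarse-grained entropy and concentration goes back to Fisher, Fröhlich and Spencer [16].

Third, costs are subadditive under unions and intersections. Generate sets $A_i$ with laws $\nu_i$ site by site, using common uniform variables. Thus $x\in A_i$ when the variable at $x$ falls below the conditional probability given the earlier sites of $A_i$. Then

$$X\Big(\text{law of }\bigcup_iA_i\Big),\ \ X\Big(\text{law of }\bigcap_iA_i\Big)\ \le\ \sum_iX(\nu_i).\tag{12}$$

To see this, let $C_l$ be the set of sites lying in at least $l$ of the $A_i$. Submodularity of $|\partial A|$ gives $\sum_lE(C_l)\le\sum_iE(A_i)$. Given all earlier uniform variables, the conditional probabilities that $x\in C_l$ are a rearrangement of those for $x\in A_i$. Since conditioning reduces entropy, $\sum_lS(C_l)\ge\sum_iS(A_i)$. Each $X$ is nonnegative, so (12) follows. This is a version of the coupling proof of the four functions theorem [17].

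We can now start the induction.

**Lemma 4.** *$(S_1)$ holds.*

*Proof.* Write $h=\lambda h^\circ$, and let $\mathcal F^\circ$ be the functional for the fields $h^\circ$, whose width is $\mu$. Then

$$\mathcal F(\nu)=\lambda\mathcal F^\circ(\nu)+(1-\lambda)\big[\nu(|\partial A|)-\tfrac T2S(\nu)\big].$$

Let $\nu^\circ$ be the Gibbs law for the fields $h^\circ+\eta$. It satisfies $\mathcal F^\circ(\nu^\circ)\le\min\mathcal F^\circ+\eta N$. By (9), $\mathbb E\nu^\circ(|\partial A|)\le2d\delta N$.

Fix an axis $i$, and let $\partial_iA$ be the boundary bonds parallel to it. Weaken these couplings by setting $\mathcal F'(\nu)=\mathcal F(\nu)-\varepsilon\nu(|\partial_iA|)$, and let $\nu'$ minimize $\mathcal F'$. Since $\varepsilon\le(1-\lambda)/2$, the inequality $\mathcal F'(\nu')\le\mathcal F'(\nu^\circ)$ gives

$$\nu'(|\partial A|)\le2\nu^\circ(|\partial A|)+TN+\eta N/\varepsilon.$$

The right side has mean at most $(5d+1)\delta N$. By symmetry among the other axes, a bond parallel to any of them is broken with averaged probability at most $6\delta$.

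In a hypercube $\{0,1\}^m$, the number of minority spins is at most the number of broken bonds, by the edge-isoperimetric inequality. Apply this to a hypercube avoiding axis $i$, and use (7) with $H_0=\eta$ and $v=\delta/4$. We find that the weakened model in field $\eta$ has down-spin density at most $7m\delta$.

Using that state as a trial state for $\mathcal F$ gives

$$\mathbb E(\min\mathcal F-\min\mathcal F')\le(\eta+14\varepsilon m\delta)N.$$

The variance is $O(N)$, so with high probability the difference is at most $16\varepsilon m\delta N$. For every $p$ with $X(p)\le\eta$, and every axis $i$, we then have

$$\varepsilon\nu_p(|\partial_iA|)=\mathcal F(\nu_p)-\mathcal F'(\nu_p)\le17\varepsilon m\delta N.$$

Isoperimetry now gives $q(p)\le17m^2\delta$. Adjacent cells differ by a translation of at most two lattice steps, so their densities differ by at most $34m\delta$ on average. The mean minority fraction of a domino is therefore at most $34m^2\delta$. Markov's inequality gives $\zeta(p)\le\zeta_1$. ∎

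The key to the induction is that cheap domain walls, even rare ones, can be stacked into a cheap profile with many defects. For a displacement $t$ of $|t|$ cell steps, let $\rho(t)$ be the fraction of cells with $p(Q)-p(Q+t)\ge1/8$.

**Lemma 5.** *Assume (11) and $\omega\le\kappa$. Suppose $X(p)\le\kappa$, and $\rho(t)\ge\rho>0$ for some $|t|\le b$. Put $\Lambda=\log_2(8b^4/\rho)$. Then some profile $p'$ satisfies*

$$X(p')\le10^4\Lambda b^4\kappa/\rho,\qquad\zeta(p')\ge\frac1{400\Lambda}.$$

*Proof.* Choose $t$ to maximize $\rho(t)/|t|^4$ over $0<|t|\le b$, so that $\rho(t)\ge\rho/b^4$. Intersect sets with profiles $p$ and $1-p(\cdot+t)$. By (10)–(12), some resulting profile $\hat p$ has $X(\hat p)\le4\kappa$. It obeys

$$p(Q)-p(Q+t)\le\hat p(Q)\le\min\{p(Q),1-p(Q+t)\}.$$

Let the *block* at $Q$ be the domino $Q\cup(Q+t)$ if $|t|=1$, and $Q$ itself otherwise. Call a block *medium* if its density under $\hat p$ lies in $[1/16,5/8]$, and *high* if its density exceeds $5/8$. Let $\rho_{\rm med}$ and $\rho_{\rm high}$ be the corresponding fractions of blocks. Their sum is at least $\rho(t)$.

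If $|t|=1$, every block has density at most $1/2$, so none is high. If $|t|\ge2$, split $t=t'+t''$ into parts whose lengths are as equal as possible. A high block requires $p(Q)-p(Q+t)>1/4$, so

$$\rho_{\rm high}\le\rho(t')+\rho(t'')\le\big[(2/3)^4+(1/2)^4\big]\rho(t)\le\rho(t)/2.$$

In both cases $\rho_{\rm high}\le\rho_{\rm med}$ and $\rho_{\rm med}\ge\rho/2b^4$.

For each cell translation $\tau$, generate a set $B^\tau$ from the Gibbs law conditioned on the translate of $\hat p$ by $\tau$. Use the same uniform variables for every $\tau$. Choose independent uniform translations $\tau_1,\tau_2,\dots$, and put $U_n=\bigcup_{i\le n}B^{\tau_i}$.

Fix the uniform variables and a block, and let $Z_n$ be the density of $U_n$ in that block. Condition on none of the first $n$ sets being high there. They remain independent and identically distributed. Let $\pi(n)$ be the conditional probability that $Z_n\ge1/16$, and take the smallest power of two $n$ with $\pi(n)\ge1/2$. Since $\pi(n)\ge1-(1-\rho_{\rm med})^n$, we have $n\le2/\rho_{\rm med}$.

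We claim that $1/16\le Z_n\le3/4$ with conditional probability at least $0.09$. There are three cases.

- If $n=1$, this is immediate, since $Z_1\le5/8$.
- Suppose $\pi(n)\le0.9$. When the density first reaches $1/16$, it is below $11/16$. To exceed $3/4$, the later sets must cover a further $1/16$ by themselves. Hence $Z_n>3/4$ has probability at most $\pi(n)^2$, and $\pi(n)-\pi(n)^2\ge0.09$.
- Suppose $n>1$ and $\pi(n)>0.9$. The two halves of the union are independent, so $Z_n<1/8$ with probability at least $(1-\pi(n/2))^2\ge1/4$. The desired probability is at least $1/4-0.1$.

The conditioning event has probability $(1-\rho_{\rm high})^n\ge4^{-n\rho_{\rm high}}\ge1/16$. A block with density in $[1/16,3/4]$ is a defective domino, or makes each domino containing it defective.

There are at most $\Lambda$ possible values of $n$. Averaging over blocks and uniform variables, we find one value for which the profile of $U_n$ has mean $\zeta$ at least $1/(200\Lambda)$. Thus $\zeta\ge1/(400\Lambda)$ with probability at least $1/(400\Lambda)$. By (10)–(12), the mean of $X$ for this profile is at most $5n\kappa+\omega\le24b^4\kappa/\rho$. Some realization therefore satisfies both bounds. ∎

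**Lemma 6.** *$(S_j)$ implies $(S_{j+1})$.*

*Proof.* Put $R=R_{j+1}$, so that $R\ge\kappa_j^{-2}$ and $R\ge d^8$. We refer to level-$j$ cells as cells and to level-$(j+1)$ cells as cubes. Let $P$ be a profile on cubes with $X(P)\le\kappa_{j+1}$. By (10) it has a refinement $p$ to cells with $X(p)\le2\kappa_{j+1}$.

We first show that almost every cube consists mostly of ordered cells. Call a cube *bad* if the mean minority fraction of its cells exceeds $\theta_j$. Let $\phi$ be the fraction of bad cubes.

Define $X_C$ as in step 3 for an isolated cube $C$ with free boundary conditions. Removing the bonds between cubes shows that, for any profile, $X$ differs from the average of the $X_C$ by at most $d/R$. Let $\Xi_C$ be the minimum of $X_C$ over bad profiles of $C$. These variables are independent, identically distributed and $R^{-d/2}$-Lipschitz.

If $\mathbb E\Xi_C\le\kappa_j/2$, gluing the minimizers would give, with high probability, a profile with $X\le\kappa_j$ and $q>\theta_j$. This contradicts $(S_j)$. So $\mathbb E\Xi_C>\kappa_j/2$. By (3) and the law of large numbers, the average of $(\kappa_j/2-\Xi_C)_+$ over cubes is at most $2d/R$ with high probability. Consequently

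$$\phi\kappa_j/2\le2\kappa_{j+1}+3d/R,\qquad\text{and so}\qquad\phi\le R^{-1/4}.$$

Next we show that nearby cells agree. Apply Lemma 5 with $\kappa=2\kappa_{j+1}$, $b=8d^2R$ and $\rho=1/R$. Here $\Lambda=O(\log R)$, and our parameters satisfy

$$10^4\Lambda b^4\kappa/\rho\le R^{-1/2}\le\kappa_j,\qquad\zeta_j<\frac1{400\Lambda}.$$

The profile $p'$ would contradict $(S_j)$. Hence $\rho(t)<1/R$ for all $|t|\le b$.

Choose $t$ uniformly among the cell translations in $[0,8dR)^d$. Call a cell $Q$ *atypical* if $|p(Q)-p(Q+t)|\ge1/8$ with probability at least $1/3$. At most a fraction $6/R$ of the cells are atypical.

Suppose $Q$ and $Q'$ are typical cells in the same cube, or in the same domino of cubes. The laws of $Q+t$ and $Q'+t$ differ in total variation by at most $1/4$. Some cell therefore has density within $1/8$ of both $p(Q)$ and $p(Q')$. It follows that $|p(Q)-p(Q')|<1/4$.

Now take a cube, or a domino of cubes, containing no bad cube, and let $\alpha$ be its fraction of atypical cells. If $\alpha\le1/2$, some typical cell in it has minority fraction at most $2\theta_j$. All its typical cells then have the same majority sign, so its own minority fraction is at most $\theta_j+\alpha$. This bound is trivial if $\alpha>1/2$. Since $\theta_j<1/64$, averaging and Markov's inequality give

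$$q(P)\le\theta_j+\phi+6/R\le\theta_{j+1},\qquad\zeta(P)\le2\phi+384/R\le\zeta_{j+1}.\qquad∎$$

It remains to read off the magnetization. At level $j$, the profiles with $X>\kappa_j$ have total Gibbs probability at most $(V+1)^{N/V}e^{-2N\kappa_j/T}$, which tends to zero. Thus $(S_j)$ gives $\limsup_N\mathbb E\langle q\rangle\le18d^{-3a/20}$.

By FKG, the averaged central spin of a fixed box with plus boundary conditions, in a field $H_0>0$, is at least $1-2f(H_0)$. We bound $f(H_0)$ by (7), taking $Y$ to be a level-$j$ cell. We then let $N\to\infty$, $j\to\infty$, $v\to0$ and $H_0\to0$, in that order. The averaged central spin at zero field is at least $1-36d^{-3a/20}$ in every box. This exceeds $1-d^{-a/10}$, which proves (ii).

In summary, an untruncated block-spin RG determines the critical disorder of the nearest-neighbor model with uniform fields to all orders in $1/d$ (Table I). The phase boundary is independent of temperature to every order over a wide range that includes $T=0$. This agrees with the irrelevance of temperature found in Refs. [3,4].

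The argument has definite limits. It needs very large $d$, and the identification of $W_c$ with $\mu J$ relies on the flat field density. It does not locate the Gaussian transition in three dimensions. Nor does it resolve the window of width $d^{-k}J$, so the order of the transition and the exponents of the critical fixed point remain undetermined.

**Table I.** Rigorous results for uniform fields at low temperature and large $d$.

| Property | This paper | Earlier published conditions |
|---|---|---|
| Long-range order | $W\le(\mu-d^{-k})J$, for any $k$ | sufficiently weak disorder [2,5] |
| Exponential decay | $W>\mu J$ | disorder at least of order $d^2J$ [7] |
| Susceptibility | of order $(W-\mu J)^{-1}$ down to $W-\mu J=d^{-k}J$ | – |
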